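\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theoremintro}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{\bf Definition}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\calT}{\mathcal T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\begin{document}

\title{Tarski numbers of groups with positive first $L^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Tarski number of every countable group with positive first $L^2$-Betti number. It is $4$ if the group has a non-abelian free subgroup, $6$ if the group is torsion, and $5$ in all other cases. The proof reduces to finitely generated groups with infinite conjugacy classes. We show that in this case long random elements are almost free: finite subgraphs of their Cayley graph have hardly more edges than vertices. It follows also that such elements converge strongly to free generators.
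\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group. The pieces of all decompositions below are translated on the right.

\begin{Definition}
A \emph{paradoxical decomposition} of $G$ with \emph{translating sets} $\{g_1,\dots,g_m\}$ and $\{h_1,\dots,h_n\}$ is a family of pairwise disjoint subsets $P_1,\dots,P_m,Q_1,\dots,Q_n$ of $G$ for which
$$P_1g_1\cup\dots\cup P_mg_m=G=Q_1h_1\cup\dots\cup Q_nh_n.$$
The \emph{Tarski number} $\calT(G)$ is the least number $m+n$ of pieces in such a decomposition.
\end{Definition}

By Tarski's theorem, $\calT(G)$ is finite exactly when $G$ is non-amenable. We will use two known lower bounds. The first is due to J\'onsson and Dekker (see \cite{Wag}), and the second to Ceccherini-Silberstein, Grigorchuk and de la Harpe \cite{CGH}.

\begin{Theorem}\label{lower}
Let $G$ be a group.
\begin{enumerate}
\item $\calT(G)\ge 4$, with equality if and only if $G$ has a non-abelian free subgroup.
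\item If $G$ is torsion, then $\calT(G)\ge 6$.
\end{enumerate}
\end{Theorem}

Upper bounds are harder to obtain in the absence of free subgroups. There is no universal one: non-amenable groups can have arbitrarily large Tarski numbers \cite{EGS}, and Golan \cite{Go} realized every integer $k\ge4$ as the Tarski number of an action of a free group. The first exact values above $4$ for groups came from the following theorem of Ershov, Golan and Sapir (see also \cite{Go5}).

\begin{Theorem}\cite[Theorem 3]{EGS}\label{EGS}
Suppose that $G$ is generated by three elements and has cost at least $5/2$. Then $\calT(G)\le6$. If one of the three generators has infinite order, then $\calT(G)\le5$.
\end{Theorem}

Let $\beta_1(G)$ denote the first $L^2$-Betti number of $G$. The cost of an infinite group is at least $\beta_1(G)+1$ \cite{Gab}, and this is how the hypothesis of Theorem \ref{EGS} is verified in \cite{EGS}. So the theorem applies to $3$-generated groups with $\beta_1(G)\ge3/2$, which are in this sense close to the free group of rank $3$. Our main result shows that neither the number of generators nor the size of $\beta_1(G)$ plays any role.

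\begin{Theoremintro}\label{thm:1}
Let $G$ be a countable group with $\beta_1(G)>0$. Then
$$\calT(G)=\begin{cases}4&\text{if $G$ has a non-abelian free subgroup,}\\ 6&\text{if $G$ is torsion,}\\ 5&\text{otherwise.}\end{cases}$$
Moreover, for every $a\in G$ of infinite order there is a paradoxical decomposition of $G$ with translating sets of the form $\{1,a\}$ and $\{1,g,h\}$.
\end{Theoremintro}

All three cases occur. Torsion groups with $\beta_1>0$ were constructed by Osin \cite{Os}, and groups of the third kind in \cite[Appendix B]{EGS}. To our knowledge, no bound independent of the group was previously known under the hypothesis $\beta_1(G)>0$. Peterson and Thom \cite{PT} found free subgroups in torsion-free groups with $\beta_1>0$ that satisfy the Atiyah conjecture. Theorem \ref{thm:1} gives $\calT(G)\le5$ for torsion-free groups without that assumption. A different paradoxical property of groups with $\beta_1>0$ is studied in \cite{OTY}. We do not know whether the hypothesis of Theorem \ref{thm:1} can be weakened to the cost being greater than $1$; compare \cite[\S5]{EGS}.

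Passing to subgroups of finite index can increase Tarski numbers without bound, both for groups \cite{EGS} and for actions \cite{Go}. This never happens when $\beta_1>0$.

\begin{Corollary}\label{cor}
Let $G$ be a countable group with $\beta_1(G)>0$.
\begin{enumerate}
\item All finite index subgroups of $G$ have Tarski number $\calT(G)$, and so do all actions of $G$ with amenable point stabilizers.
\item If $G$ is a quotient of a subgroup of a group $\Gamma$, then $\calT(\Gamma)\le6$.
\item If $G$ is finitely generated, then every finitely generated group quasi-isometric to $G$ has Tarski number at most $6$.
\end{enumerate}
\end{Corollary}

The translating elements in Theorem \ref{thm:1} are found by a random choice. The property that we need from them is the following.

\begin{Definition}
Let $C$ be a subgroup of $G$ and $\eps>0$. A tuple $(t_1,\dots,t_k)$ of elements of $G$ is \emph{$\eps$-sparse modulo $C$} if for all finite sets $A_1,\dots,A_k\sub G$, the set $\bigcup_{i}(A_i\cup A_it_i)$ meets at least $(1-\eps)\sum_i|A_i|$ left cosets of $C$. If $C$ is trivial, we say that the tuple is \emph{$\eps$-sparse}.
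\end{Definition}

Thus a tuple is $\eps$-sparse when every finite set of $e$ edges of its Cayley graph has at least $(1-\eps)e$ endpoints. Recall that a group is \emph{ICC} if all its non-trivial conjugacy classes are infinite.

\begin{Theoremintro}\label{thm:2}
Let $G$ be an ICC group with $\beta_1(G)>0$, generated by a finite symmetric set $S$, and let $C\le G$ be trivial or infinite cyclic. Let $t_1,\dots,t_k$ be the endpoints of $k$ independent simple random walks of length $N$ with respect to $S$. Then for every $\eps>0$, the probability that $(t_1,\dots,t_k)$ is $\eps$-sparse modulo $C$ tends to $1$ as $N\to\infty$.
\end{Theoremintro}

In a torsion group the elements $t_i$ are never free. Nevertheless, operator norms cannot tell them from free generators in the limit. Let $F_k$ be the free group of rank $k$.

\begin{Theoremintro}\label{thm:3}
Let $G$ and $t_1,\dots,t_k$ be as in Theorem \ref{thm:2}, with $k\ge2$. For every $f\in\mathbb C[F_k]$,
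$$\|f(t_1,\dots,t_k)\|_{C^*_r(G)}\longrightarrow\|f\|_{C^*_r(F_k)}$$
in probability as $N\to\infty$. In particular, the spectral radius of the simple random walk with steps $t_i^{\pm1}$ tends to Kesten's value $\sqrt{2k-1}/k$.
\end{Theoremintro}

As in \cite{EGS}, paradoxical decompositions are obtained by counting edges and applying Hall's theorem. The new part is the way in which the edges are counted. An unbounded cocycle $b\colon G\to\ell^2(G)$ assigns to each edge $(g,gt_i)$ the vector $b(gt_i)-b(g)$. The vectors assigned to a finite graph span a space whose dimension is at most the number of vertices. We show that they are almost orthogonal on average, so this dimension is close to the number of edges. Almost orthogonality has to hold for all finite graphs at once. This uniformity comes from non-amenability, through the fact that the average of the regular representation along one random walk trajectory has small norm.

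\vskip .12cm
{\bf Organization.} Section \ref{sec:sparse} turns sparse tuples into paradoxical decompositions. Section \ref{sec:cocycles} collects what we need about $L^2$-Betti numbers and cocycles. The estimates for random walks are in Section \ref{sec:walks}. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:3} in Section \ref{sec:norms}.

\section{Sparse tuples and paradoxical decompositions}\label{sec:sparse}

We begin with a standard lemma.

\begin{Lemma}\label{lift}
Let $K\triangleleft H\le G$, and let $S_1,S_2$ be finite subsets of $H$. If the images of $S_1,S_2$ are translating sets of a paradoxical decomposition of $H/K$, then $S_1,S_2$ are translating sets of a paradoxical decomposition of $G$.
\end{Lemma}

\begin{proof}
Take the preimages of the pieces in $H$ and multiply them on the left by a set of representatives of the left cosets of $H$ in $G$.
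\end{proof}

We use Hall's theorem in the following form. A family of finite sets has a system of distinct representatives provided that, for every $n$, any $n$ members of the family have at least $n$ elements in their union.

\begin{Proposition}\label{pieces}
Let $G$ be a group.
\begin{enumerate}
\item If $(t_1,t_2,t_3,t_4)$ is $\frac12$-sparse, then $G$ has a paradoxical decomposition with translating sets $\{1,t_1^{-1},t_2^{-1}\}$ and $\{1,t_3^{-1},t_4^{-1}\}$.
\item If $a$ has infinite order and $(t_1,t_2)$ is $\frac12$-sparse modulo $\la a\ra$, then $G$ has a paradoxical decomposition with translating sets $\{1,a\}$ and $\{1,t_1^{-1},t_2^{-1}\}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Put $T=\{1,t_1,t_2\}$ and $T'=\{1,t_3,t_4\}$. Sparseness, applied to the sets $A,A,A',A'$, gives $|AT\cup A'T'|\ge|A|+|A'|$ for all finite $A,A'\sub G$. By Hall's theorem there are maps $\tau\colon G\to T$ and $\tau'\colon G\to T'$ such that the elements $g\tau(g)$ and $g\tau'(g)$, for $g\in G$, are all distinct. The sets
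$$P_t=\{gt:\tau(g)=t\}\quad(t\in T),\qquad Q_t=\{gt:\tau'(g)=t\}\quad(t\in T')$$
are pairwise disjoint, and $G=\bigcup_{t\in T}P_tt^{-1}=\bigcup_{t\in T'}Q_tt^{-1}$.

(2) With $T$ as above, $AT$ meets at least $|A|$ left cosets of $\la a\ra$ for every finite $A$. So there is a map $\tau\colon G\to T$ such that the cosets $g\tau(g)\la a\ra$ are all distinct. The sets $Q_t=\{gt:\tau(g)=t\}$ are pairwise disjoint and $G=\bigcup_{t\in T}Q_tt^{-1}$. Their union is contained in a set $D$ of representatives of the left cosets of $\la a\ra$. Put
$$P_1=\bigcup_{n\ge1}Da^n,\qquad P_2=\bigcup_{n\ge1}Da^{-n}.$$
Since $a$ has infinite order, $P_1$, $P_2$ and $D$ are pairwise disjoint. Finally, $G=P_1\cup P_2a$.
\end{proof}

\section{$L^2$-Betti numbers and cocycles}\label{sec:cocycles}

Let $\lambda$ be the left regular representation of $G$ on $\ell^2(G)$. We usually write $g\xi$ for $\lambda(g)\xi$. A \emph{cocycle} is a map $b\colon G\to\ell^2(G)$ with $b(gh)=b(g)+gb(h)$. It is a \emph{coboundary} if $b(g)=\xi-g\xi$ for some $\xi\in\ell^2(G)$. Cocycles and coboundaries form modules $Z^1\supseteq B^1$ over the group von Neumann algebra, which acts on $\ell^2(G)$ on the right. We write $\dim$ for the von Neumann dimension of such modules. It is additive in short exact sequences, and $\dim\ell^2(G)=1$ \cite[Chapter 6]{Lu}.

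The following facts are known. For (1) and (2) see \cite{CG,Lu}, for (3) see \cite[\S5]{Gab}, and for (4) see \cite{BV} and \cite[\S2]{PT}.

\begin{Theorem}\label{betti}
Let $G$ be a countable group.
\begin{enumerate}
\item If $G$ is finite or has an infinite amenable normal subgroup, then $\beta_1(G)=0$.
\item If $K\triangleleft G$ is finite, then $\beta_1(G/K)=|K|\beta_1(G)$. If $H\le G$ has finite index, then $\beta_1(H)=[G:H]\beta_1(G)$.
\item If $G$ is the union of an increasing sequence of subgroups $G_n$, then $\beta_1(G)\le\liminf\beta_1(G_n)$.
\item $\beta_1(G)=\dim(Z^1/B^1)$.
\end{enumerate}
\end{Theorem}

In particular, a group with $\beta_1>0$ is non-amenable.

\begin{Lemma}\label{vanish}
Suppose that $\beta_1(G)>0$, and let $C\le G$ be trivial or infinite cyclic. Then there is a cocycle with real values which is not a coboundary and is constant on every left coset of $C$.
\end{Lemma}

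\begin{proof}
If $C$ is trivial, Theorem \ref{betti}(4) gives a cocycle which is not a coboundary. Let $C=\la a\ra$ be infinite. No non-zero vector of $\ell^2(G)$ is fixed by $a$. Hence $B^1\cong\ell^2(G)$ and $\dim Z^1=1+\beta_1(G)>1$. So the module map $Z^1\to\ell^2(G)$, $b\mapsto b(a)$, has a non-zero element $b$ in its kernel. We have $b(ga)=b(g)$ for all $g$. If $b(g)=\xi-g\xi$ for all $g$, then $a\xi=\xi$ and therefore $b=0$. Thus $b$ is not a coboundary. In both cases the real part or the imaginary part of the cocycle is as required.
\end{proof}

From now until Section \ref{sec:norms}, $\ell^2(G)$ is the real Hilbert space. For a finite symmetric generating set $S$, let $P=|S|^{-1}\sum_{s\in S}\lambda(s)$. By Kesten's theorem \cite{Ke}, $\|P\|<1$ when $G$ is non-amenable.

\begin{Lemma}\label{harmonic}
Let $G=\la S\ra$ be non-amenable and let $b$ be a cocycle. There is a vector $\xi$ such that the cocycle $b_0(g)=b(g)-(\xi-g\xi)$ satisfies $\sum_{s\in S}b_0(s)=0$.
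\end{Lemma}

\begin{proof}
Take $\xi=(1-P)^{-1}\big(|S|^{-1}\sum_{s\in S}b(s)\big)$.
\end{proof}

The last lemma of this section is a variant of the familiar bound on the rank of a matrix close to the identity (see \cite{Al}).

\begin{Lemma}\label{rank}
Let $(u_e)_{e\in E}$ and $(c_e)_{e\in E}$ be finite families in a real Hilbert space, and let $r$ be the dimension of the linear span of the vectors $c_e$. Then
$$\sum_{e}\big(\|u_e\|^2-\|u_e-c_e\|^2\big)\le\Big(r\sum_{e,e'}\la u_e,u_{e'}\ra^2\Big)^{1/2}.$$
\end{Lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the span of the $c_e$, and let $T\eta=\sum_e\la\eta,u_e\ra u_e$. Since $\|u_e-\Pi u_e\|\le\|u_e-c_e\|$, the left-hand side is at most $\sum_e\|\Pi u_e\|^2=\operatorname{tr}(\Pi T)$. This is at most the product of the Hilbert--Schmidt norms of $\Pi$ and $T$, which is the right-hand side.
\end{proof}

\section{Overlaps of random walk trajectories}\label{sec:walks}

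In this section $G$ is a non-amenable ICC group generated by a finite symmetric set $S$, and $\rho=\|P\|<1$. Let $s_1,s_2,\dots$ be independent uniformly distributed elements of $S$, the \emph{steps}. Put $p_0=1$ and $p_j=s_1\cdots s_j$. For every $g\in G$ we have $\Prob(p_m=g)\le\|P^m\|\le\rho^m$. By conditioning, we obtain the following principle.
\begin{itemize}
\item[$(*)$] If an equation determines the product of $m$ consecutive steps in terms of random variables independent of those steps, then it holds with probability at most $\rho^m$.
\end{itemize}

The first lemma is an application of van der Corput's trick.

\begin{Lemma}\label{vdc}
The norms $\theta_N=\big\|\frac1N\sum_{j=0}^{N-1}\lambda(p_j)\big\|$ tend to $0$ almost surely.
\end{Lemma}

\begin{proof}
Fix $H\ge1$ and put $Y_j=\frac1H\sum_{h=0}^{H-1}\lambda(p_j^{-1}p_{j+h})$. The operators $\sum_{j<N}\lambda(p_j)$ and $\sum_{j<N}\lambda(p_j)Y_j$ differ in norm by at most $2H$. For a unit vector $\xi$,
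$$\Big\|\frac1N\sum_{j<N}\lambda(p_j)Y_j\xi\Big\|^2\le\frac1N\sum_{j<N}\|Y_j\xi\|^2\le\Big\|\frac1N\sum_{j<N}Y_j^*Y_j\Big\|.$$
The operator $Y_j^*Y_j$ is a fixed function of $s_{j+1},\dots,s_{j+H-1}$, so it takes finitely many values. By the law of large numbers, the last average converges almost surely in norm to
$$\E(Y_0^*Y_0)=\frac1{H^2}\sum_{0\le h,h'<H}P^{|h-h'|}.$$
Hence $\limsup\theta_N^2\le\frac{2}{H(1-\rho)}$ almost surely. Now let $H\to\infty$.
\end{proof}

Call a map $\varphi\colon S\to\ell^2(G)$ \emph{centered} if $\sum_{s}\varphi(s)=0$. For such a map put
$$\sigma(\varphi)^2=\frac1{|S|}\sum_{s\in S}\|\varphi(s)\|^2,\qquad U_N(\varphi)=\sum_{j=0}^{N-1}p_j\varphi(s_{j+1}).$$
The sequence $U_N(\varphi)$ is a martingale, so
\begin{equation}\label{mart}
\E\|U_N(\varphi)\|^2=N\sigma(\varphi)^2.
\end{equation}
If $b_0$ is a cocycle whose restriction to $S$ is centered, then $U_N(b_0|_S)=b_0(p_N)$.

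For the rest of the section, fix a centered map $\varphi$ such that all the functions $\varphi(s)$ are supported on a finite set $F\sub G$. Put $B=FF^{-1}$ and $L=\max_s\|\varphi(s)\|$. For $g,g'\in G$ and $s,s'\in S$,
\begin{equation}\label{supp}
|\la g\varphi(s),g'\varphi(s')\ra|\le L^2,\qquad\text{and}\quad\la g\varphi(s),g'\varphi(s')\ra=0\ \text{ unless }\ g^{-1}g'\in B.
\end{equation}
Let $u=N^{-1/2}U_N(\varphi)$. A much more general statement in the spirit of the next lemma is proved in \cite{EO}.

\begin{Lemma}\label{length}
As $N\to\infty$, we have $\|u\|\to\sigma(\varphi)$ in probability.
\end{Lemma}

\begin{proof}
Write
$$\|u\|^2=\frac1N\sum_{j<N}\|\varphi(s_{j+1})\|^2+\frac2N\sum_{j<N}D_j,\qquad D_j=\la U_j(\varphi),p_j\varphi(s_{j+1})\ra.$$
The first term tends to $\sigma(\varphi)^2$. By \eqref{supp}, $|D_j|$ is at most $L^2$ times the number of $i<j$ with $p_i^{-1}p_j\in B$. By $(*)$ and the triangle inequality, $(\E D_j^2)^{1/2}\le L^2\sum_{m\ge1}(|B|\rho^m)^{1/2}$, a bound independent of $j$. The $D_j$ are martingale differences, so the second term has second moment $O(1/N)$.
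\end{proof}

For a function $w\colon G\to[0,\infty)$ define
$$[w]=\sup_{A,A'}\ \frac1{\sqrt{|A||A'|}}\sum_{g\in A,\ g'\in A'}w(g^{-1}g'),$$
where $A$ and $A'$ range over the non-empty finite subsets of $G$. This quantity is monotone, positively homogeneous and subadditive in $w$. Each $x\in G$ equals $g^{-1}g'$ for at most $\min(|A|,|A'|)$ pairs $(g,g')$, so
\begin{equation}\label{l1}
[w]\le\sum_{x\in G}w(x).
\end{equation}

The following is the main estimate of the paper.

\begin{Proposition}\label{overlap}
Let $v$ be an independent copy of $u$. Put $w(x)=\la u,xv\ra^2$. Put $w_0(x)=\la u,xu\ra^2$ for $x\ne1$, and $w_0(1)=0$. Then $[w]\to0$ and $[w_0]\to0$ in probability as $N\to\infty$.
\end{Proposition}

\begin{proof}
Let $(q_l)$ denote the walk that defines $v$ when we estimate $[w]$, and let $q_l=p_l$ when we estimate $[w_0]$. Let $\theta_N'$ be the norm from Lemma \ref{vdc} for the walk $(q_l)$. All indices $j,l,j',l'$ below lie in $\{0,\dots,N-1\}$.

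Say that a pair $(j,l)$ \emph{produces} $x$ if $x\in p_jBq_l^{-1}$, and let $M(x)$ be the number of pairs that produce $x$. By \eqref{supp}, the function that we are estimating is at most $L^4M(x)^2/N^2$.

\vskip .12cm
\emph{Step 1. The first power of $M$.} Let $A\sub G$ be finite. Inversion in $G$ takes the function $\sum_j1_{Ap_j}$ to $\sum_j\lambda(p_j)^*1_{A^{-1}}$. Hence $\|\sum_j1_{Ap_j}\|\le N\theta_N|A|^{1/2}$. The same holds for the walk $(q_l)$ with $\theta_N'$. Therefore
\begin{align*}
\sum_{g\in A,\ g'\in A'}M(g^{-1}g')&=\sum_{y\in B}\sum_{j,l}|Ap_jy\cap A'q_l|
=\sum_{y\in B}\Big\la\sum_j1_{Ap_jy},\sum_l1_{A'q_l}\Big\ra\\
&\le|B|N^2\theta_N\theta_N'\sqrt{|A||A'|}.
\end{align*}
That is, $[M]\le|B|N^2\theta_N\theta_N'$.

\vskip .12cm
\emph{Step 2. The square of $M$.} Fix an integer $h\ge1$. Call two pairs $(j,l)$ and $(j',l')$ \emph{distant} if $\max(|j-j'|,|l-l'|)>h$. For a set $\Omega$ of pairs, let $M_\Omega(x)$ be the number of pairs in $\Omega$ that produce $x$. Then $M_\Omega(x)^2$ is at most $(2h+1)^2M(x)$ plus the number of ordered choices of two distant pairs in $\Omega$ that both produce $x$. If $(j,l)$ and $(j',l')$ produce the same element, then
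\begin{equation}\label{coinc}
p_j^{-1}p_{j'}=y\,q_l^{-1}q_{l'}\,(y')^{-1}
\end{equation}
for some $y,y'\in B$. Let $R_\Omega$ be the number of tuples $(j,l,j',l',y,y')$ satisfying \eqref{coinc} in which $(j,l)$ and $(j',l')$ are distant pairs in $\Omega$. Step 1 and \eqref{l1} give
\begin{equation}\label{square}
[M_\Omega^2]\le(2h+1)^2|B|N^2\theta_N\theta_N'+R_\Omega.
\end{equation}
Put $\gamma(h)=\sum_{m>h}m\rho^m$, and note that $\gamma(h)\to0$ as $h\to\infty$.

\vskip .12cm
\emph{Step 3. Independent walks.} Let $\Omega$ be the set of all pairs. By $(*)$, equation \eqref{coinc} holds with probability at most $\rho^m$, where $m=\max(|j-j'|,|l-l'|)$. At most $8mN^2$ quadruples $(j,l,j',l')$ have a given value $m\geq 1$. Hence $\E R_\Omega\le8|B|^2N^2\gamma(h)$.

Divide \eqref{square} by $N^2$. For fixed $h$, the first term on the right tends to $0$ by Lemma \ref{vdc}. By Markov's inequality, for every $\eta>0$,
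$$\limsup_{N\to\infty}\Prob([w]>2\eta)\le8L^4|B|^2\gamma(h)/\eta.$$
Since $h$ is arbitrary, $[w]\to0$ in probability.

\vskip .12cm
\emph{Step 4. One walk, away from the diagonal.} Now $q_l=p_l$. Divide the pairs into the sets
$$\Omega_+=\{l-j>h\},\qquad\Omega_-=\{j-l>h\},\qquad\Omega_0=\{|j-l|\le h\}.$$
Consider distant pairs $(j,l)$ and $(j',l')$ in $\Omega_+$. The steps occurring on the left and on the right of \eqref{coinc} are indexed, respectively, by the integer intervals
$$I=(\min(j,j'),\max(j,j')]\quad\text{and}\quad I'=(\min(l,l'),\max(l,l')].$$
If $I\cap I'=\emptyset$, we argue as in Step 3. These quadruples contribute at most $8|B|^2N^2\gamma(h)$ to $\E R_{\Omega_+}$.

Suppose that $I\cap I'\neq\emptyset$. Since $l>j+h$ and $l'>j'+h$, the sets
$$I\setminus I'=(\min(j,j'),\min(l,l')]\quad\text{and}\quad I'\setminus I=(\max(j,j'),\max(l,l')]$$
are intervals of length greater than $h$. Let $m$ be the larger of the two lengths. The steps of the corresponding interval occur in \eqref{coinc} exactly once, as a consecutive block. So \eqref{coinc} holds with probability at most $\rho^m$, by $(*)$. Given $j$, $j'$ and $m$, there are at most $2m$ choices of the two lengths, and hence at most $4m$ choices of $(l,l')$.

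Altogether, $\E R_{\Omega_+}\le12|B|^2N^2\gamma(h)$. By symmetry, the same bound holds for $\Omega_-$.

\vskip .12cm
\emph{Step 5. One walk, near the diagonal.} Let $B_h=\big(B(S\cup\{1\})^h\big)\setminus\{1\}$. If $(j,l)\in\Omega_0$ produces $x\ne1$, then $p_j^{-1}xp_j\in Bp_l^{-1}p_j$, so $p_j^{-1}xp_j\in B_h$. Each $j$ occurs in at most $2h+1$ pairs of $\Omega_0$. Therefore
$$\E\sum_{x\ne1}M_{\Omega_0}(x)^2\le(2h+1)^2\sum_{z,z'\in B_h}\sum_{j,j'}\Prob\big(p_jzp_j^{-1}=p_{j'}z'p_{j'}^{-1}\big).$$
The last probability equals $\Prob(p_m^{-1}zp_m=z')$, where $m=|j-j'|$. The sequence $p_m^{-1}zp_m$ is a symmetric irreducible Markov chain on the conjugacy class of $z$. This class is infinite, so the chain is not positive recurrent, and its transition probabilities tend to $0$. It follows that, for fixed $h$,
$$\E\sum_{x\ne1}M_{\Omega_0}(x)^2=o(N^2).$$

Finally, $M^2\le3(M_{\Omega_+}^2+M_{\Omega_-}^2+M_{\Omega_0}^2)$. By \eqref{l1} and \eqref{square},
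$$[w_0]\le6L^4(2h+1)^2|B|\theta_N^2+\frac{3L^4}{N^2}\Big(R_{\Omega_+}+R_{\Omega_-}+\sum_{x\ne1}M_{\Omega_0}(x)^2\Big).$$
For fixed $h$, the first term tends to $0$ almost surely, and the second has expectation at most $72L^4|B|^2\gamma(h)+o(1)$. We conclude as in Step 3.
\end{proof}

\section{Computation of the Tarski numbers}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $b$ be a cocycle given by Lemma \ref{vanish}, and write $b(g)=b_0(g)+\xi-g\xi$ as in Lemma \ref{harmonic}. Since $b$ is not a coboundary and $S$ generates $G$, the cocycle $b_0$ does not vanish on $S$. After rescaling we may assume that $\sigma(b_0|_S)=1$.

Let $0<\delta<1/10$ be small enough that
\begin{equation}\label{delta}
\frac{\big((1-\delta)^2-4\delta^2\big)^2}{(1+\delta)^4+\delta}\ge1-\eps.
\end{equation}
For a finite set $F\sub G$, let $\varphi(s)$ be the product of the function $b_0(s)$ with $1_F$. The map $\varphi$ is centered. Choose $F$ so large that $\sigma(b_0|_S-\varphi)\le\delta^2$. Then $1-\delta^2\le\sigma(\varphi)\le1$.

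For $i=1,\dots,k$, let $u_i$ be the vector $N^{-1/2}U_N(\varphi)$ computed along the $i$-th walk, and let $c_i=N^{-1/2}b(t_i)$. By \eqref{mart}, applied to $b_0|_S-\varphi$, and Markov's inequality,
$$\Prob\big(\|N^{-1/2}b_0(t_i)-u_i\|>\delta\big)\le\delta^2.$$
Also $\|c_i-N^{-1/2}b_0(t_i)\|\le2N^{-1/2}\|\xi\|$, which is at most $\delta$ for large $N$. Combine this with Lemma \ref{length} and Proposition \ref{overlap}. With probability at least $1-k\delta^2-o(1)$, the following hold for all $i$ and $i'$.
\begin{enumerate}
\item[(a)] $\|c_i-u_i\|\le2\delta$ and $1-\delta\le\|u_i\|\le1+\delta$.
\item[(b)] $[w_{ii'}]\le\delta/k$, where $w_{ii'}(x)=\la u_i,xu_{i'}\ra^2$, except that $w_{ii}(1)=0$.
\end{enumerate}
We claim that (a) and (b) imply that $(t_1,\dots,t_k)$ is $\eps$-sparse modulo $C$. This will finish the proof, because $\delta$ can be taken arbitrarily small.

Let $A_1,\dots,A_k$ be finite subsets of $G$, not all empty, and let $E=\{(g,i):g\in A_i\}$. For $e=(g,i)\in E$ put $u_e=gu_i$ and $c_e=gc_i$. By (b),
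$$\sum_{e\ne e'}\la u_e,u_{e'}\ra^2=\sum_{i,i'}\ \sum_{g\in A_i,\ g'\in A_{i'}}w_{ii'}(g^{-1}g')\le\frac\delta k\Big(\sum_i|A_i|^{1/2}\Big)^2\le\delta|E|.$$
Let $r$ be the dimension of the linear span of the vectors $c_e$. By (a) and Lemma \ref{rank},
$$\big((1-\delta)^2-4\delta^2\big)|E|\le\Big(r\big((1+\delta)^4+\delta\big)|E|\Big)^{1/2}.$$
So $r\ge(1-\eps)|E|$, by \eqref{delta}.

On the other hand, $c_{(g,i)}=N^{-1/2}(b(gt_i)-b(g))$. Thus all the $c_e$ lie in the span of $b(V)$, where $V=\bigcup_i(A_i\cup A_it_i)$. Since $b$ is constant on left cosets of $C$, the set $V$ meets at least $r$ of these cosets. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $a\in G$ be trivial or of infinite order. By Theorem \ref{betti}(3), $a$ lies in a finitely generated subgroup $H$ with $\beta_1(H)>0$. Let $K$ be the set of elements of $H$ whose conjugacy class in $H$ is finite. It is a normal subgroup of $H$. Every finitely generated subgroup of $K$ has center of finite index, so $K$ is amenable. By Theorem \ref{betti}(1), $K$ is finite.

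Since $K$ is finite, an element of $H$ whose image has a finite conjugacy class in $H/K$ belongs to $K$. Hence $H/K$ is ICC. Moreover $\beta_1(H/K)>0$ by Theorem \ref{betti}(2), so Theorem \ref{thm:2} applies to $H/K$.

Taking $C$ trivial, we obtain a $\frac12$-sparse $4$-tuple in $H/K$. By Proposition \ref{pieces}(1) and Lemma \ref{lift}, $\calT(G)\le6$.

If $a$ has infinite order, then so does $aK$, and we obtain a pair in $H/K$ which is $\frac12$-sparse modulo $\la aK\ra$. By Proposition \ref{pieces}(2) and Lemma \ref{lift}, $G$ has a paradoxical decomposition with translating sets of the form $\{1,a\}$ and $\{1,g,h\}$. Thus $\calT(G)\le5$ unless $G$ is torsion.

These two upper bounds and Theorem \ref{lower} give the stated values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A subgroup of finite index has positive first $L^2$-Betti number by Theorem \ref{betti}(2). It is torsion, or has a non-abelian free subgroup, exactly when $G$ does. An action of $G$ with amenable point stabilizers has Tarski number $\calT(G)$ by a theorem of Golan \cite[\S1]{Go}.

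(2) This follows from Lemma \ref{lift}.

(3) Among finitely generated groups, positivity of $\beta_1$ is invariant under quasi-isometry \cite{BV}.
\end{proof}

\section{Strong convergence}\label{sec:norms}

Let $x_1,\dots,x_k$ be a basis of $F_k$, and let $X=\{x_1^{\pm1},\dots,x_k^{\pm1}\}$. A tuple $t=(t_1,\dots,t_k)$ in a group $G$ defines a homomorphism $F_k\to G$. We write $gw$ for the product of $g\in G$ with the image of $w\in F_k$. For $f\in\mathbb C[F_k]$, we write $\|f(t)\|$ for the norm of the image of $f$ in $C^*_r(G)$, and $\|f\|$ for the norm of $f$ in $C^*_r(F_k)$. We first show that sparse tuples satisfy an approximate form of Haagerup's inequality \cite{Ha}.

\begin{Lemma}\label{haagerup}
Let $n\ge1$, and let $t$ be $\frac1{n+1}$-sparse. If $f\in\mathbb C[F_k]$ is supported on reduced words of length $\ell$, then
$$\|f(t)\|\le(\ell+1)\Big(1+\frac{(2k)^\ell}{n}\Big)\|f\|_2.$$
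\end{Lemma}

\begin{proof}
Regard $(g,i)$ as an edge with endpoints $g$ and $gt_i$. Take $n$ copies of each edge and $n+1$ copies of each vertex. By sparseness and Hall's theorem, the copies of the edges can be matched injectively to copies of their endpoints. Let $\omega(g,x_i)$ be the proportion of the copies of $(g,i)$ that are matched to copies of $g$, and put $\omega(gt_i,x_i^{-1})=1-\omega(g,x_i)$. Then $\omega\colon G\times X\to[0,1]$ satisfies
\begin{equation}\label{orient}
\omega(g,x)+\omega(gx,x^{-1})=1,\qquad\sum_{x\in X}\omega(g,x)\le1+\frac1n.
\end{equation}
For reduced words, define $\alpha(g,1)=1$ and $\alpha(g,ux)=\omega(gu,x)$, where $x\in X$ is the last letter. By \eqref{orient}, the sum of $\alpha(g,ux)$ over the reduced one-letter extensions $ux$ of $u$ is at most $\alpha(g,u)+1/n$. By induction, for $j\le\ell$,
\begin{equation}\label{sphere}
\sum_{|u|=j}\alpha(g,u)\le W:=1+\frac{(2k)^\ell}n.
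\end{equation}

Let $w$ be a reduced word of length $\ell$, and for $0\le j\le\ell$ write $w=u_jv_j$ with $|u_j|=j$. Put $\alpha_j=\alpha(g,u_j)$ and $\alpha_{\ell+1}=0$. By \eqref{orient}, $\alpha(gw,v_j^{-1})=1-\alpha_{j+1}$. Since $\alpha_j-\alpha_{j+1}\le\min(\alpha_j,1-\alpha_{j+1})$, we get
$$1=\sum_{j=0}^\ell(\alpha_j-\alpha_{j+1})\le\sum_{j=0}^\ell\alpha(g,u_j)^{1/2}\,\alpha(gw,v_j^{-1})^{1/2}.$$

Now let $\xi,\eta\in\ell^2(G)$ be non-negative. Insert the last inequality into the sum below, put $z=gu_j$, and apply the Cauchy--Schwarz inequality to the sum over $(u_j,v_j)$. This gives
$$\sum_{g,w}|f(w)|\,\xi(g)\eta(gw)\le\|f\|_2\sum_{j=0}^\ell\sum_{z\in G}\xi_j(z)\eta_j(z),$$
where
$$\xi_j(z)^2=\sum_{|u|=j}\xi(zu^{-1})^2\alpha(zu^{-1},u),\qquad\eta_j(z)^2=\sum_{|v|=\ell-j}\eta(zv)^2\alpha(zv,v^{-1}).$$
By \eqref{sphere}, $\|\xi_j\|^2\le W\|\xi\|^2$ and $\|\eta_j\|^2\le W\|\eta\|^2$. So $f(t)$ has norm at most $(\ell+1)W\|f\|_2$ in the right regular representation, which is equivalent to the left one.
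\end{proof}

The passage from such inequalities to convergence of norms by taking high powers is well known; see for instance \cite{LM}.

\begin{proof}[Proof of Theorem \ref{thm:3}]
By Theorem \ref{thm:2}, it suffices to prove the following deterministic statement: if $t^{(n)}$ is a $\frac1{n+1}$-sparse $k$-tuple for each $n$, then $\|f(t^{(n)})\|\to\|f\|$ for every $f\in\mathbb C[F_k]$.

Fix a non-principal ultrafilter on $\mathbb N$ and let $\nu(f)$ be the limit of $\|f(t^{(n)})\|$ along it. Then $\nu$ is a $C^*$-seminorm on $\mathbb C[F_k]$ with $\nu(1)=1$. Suppose that $f$ is supported on words of length at most $d$. Splitting $(f^*f)^m$ according to word length and applying Lemma \ref{haagerup}, we obtain
$$\nu(f)^{2m}=\nu\big((f^*f)^m\big)\le(2dm+1)^2\|(f^*f)^m\|_2\le(2dm+1)^2\|f\|^{2m}.$$
Letting $m\to\infty$ gives $\nu(f)\le\|f\|$. So $\nu$ extends to a non-zero $C^*$-seminorm on $C^*_r(F_k)$. This algebra is simple \cite{Po}, and therefore $\nu(f)=\|f\|$. Since the ultrafilter was arbitrary, the statement follows.

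For the last assertion of the theorem, take $f=\frac1{2k}\sum_{x\in X}x$.
\end{proof}

\end{document}
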